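\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}{\mathbf n}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\sym}{sym}

\begin{document}

\title[A sub-Weyl bound with joint ramification]{A sub-Weyl bound for Rankin--Selberg $L$-functions with joint ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be newforms of levels $N^\delta$ and $N$, both powers of a fixed odd prime. Assuming nonnegativity of central values, Peng proved the Weyl bound $L(1/2,f\times g)\ll N^{1/3+\eps}$ for $1/3\le\delta\le 2/3$. Under a hypothesis of the same kind we go below the Weyl exponent, for every $f$ when $\delta<2/21$ and for all but $O(N^\eps)$ forms $f$ when $\delta<2/3$. The hypothesis is known for Eisenstein series and for certain theta series. In particular we prove unconditionally that $L(1/2,f\otimes\chi)\ll q^{25/76+\eps}$ for a fixed form $f$ of level one and a character $\chi$ of conductor $q=p^n$.
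\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An automorphic $L$-function of analytic conductor $C$ satisfies the convexity bound $L(1/2)\ll C^{1/4+\eps}$, while the Lindel\"of hypothesis predicts $C^\eps$. Several methods stop at the intermediate bound $C^{1/6+\eps}$, which is called the Weyl bound. For $\mathrm{GL}_1$ one can go further in the $t$-aspect and, by work of Mili\'cevi\'c \cite{Mil}, for characters modulo a high power of a fixed prime. For twists of a fixed cusp form by such characters, Blomer and Mili\'cevi\'c \cite{BM} reached the Weyl bound, and we know of no smaller exponent. (See \cite{HMQ} for estimates beyond the Weyl barrier for certain $\mathrm{GL}_2$ exponential sums.)

For $\mathrm{GL}_2\times\mathrm{GL}_2$, subconvexity with one factor fixed is due in general to Michel and Venkatesh \cite{MV}, and Humphries and Yang \cite{HY} made the saving explicit. Hu, Michel and Nelson \cite{HMN} allow both factors to vary and to ramify at the same places. Strong exponents in hybrid level ranges were obtained from first moments by Holowinsky and Templier \cite{HT} and by Hu \cite{Hu}. The closest work to ours is that of Peng \cite{Peng}. For holomorphic newforms $f$ and $g$ of levels $M=p^{\cc_1}$ and $N=p^{\cc_2}$, with $\cc_1\ge3$ and $\delta=\cc_1/\cc_2<1$, it gives
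\begin{equation}\label{peng}
L(1/2,f\times g)\ll N^{\max\{\frac{1-\delta}2,\ \frac13,\ \frac\delta2\}+\eps},
\end{equation}
provided that the central values are nonnegative on a family containing $f$. The conductor is $N^2$, so this is the Weyl bound when $1/3\le\delta\le2/3$.

We show that the exponent $1/3$ can be lowered. Fix an odd prime $p$, an even weight $\kappa\ge4$ and a weight $\iota\ge1$. Throughout, $g$ is one of the following:
\begin{enumerate}
\item[(a)] a holomorphic cuspidal newform of weight $\iota$ and level $N=p^{\cc_2}$ with real Hecke eigenvalues, for example one with trivial nebentypus;
\item[(b)] the Eisenstein newform of level $N=p^{\cc_2}$ with $\lambda_g(n)=\sum_{ab=n}\chi_0(a)\bar\chi_0(b)$, where $\chi_0$ is a primitive character modulo $\sqrt N$.
\end{enumerate}
Let $\mathcal B$ be the set of cuspidal newforms of weight $\kappa$, trivial nebentypus and level dividing $N/p$.

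\begin{theorem}\label{main}
Suppose that
\begin{equation}\label{pos}
L(1/2,f'\times g)\ge0\qquad\text{for all }f'\in\mathcal B.
\end{equation}
Let $f\in\mathcal B$ have level $M=p^{\cc_1}=N^\delta$.
\begin{enumerate}
\item If $0\le\delta<2/21$, then
\[
L(1/2,f\times g)\ll N^{\max\{\frac{25}{76},\ \frac{8+7\delta}{26}\}+\eps}.
\]
\item There is a set $\mathcal E\subset\mathcal B$ of $O(N^\eps)$ forms, independent of $g$, such that if $0\le\delta<2/3$ and $f\notin\mathcal E$, then
\[
L(1/2,f\times g)\ll N^{\max\{\frac{25}{76},\ \frac{6+\delta}{20}\}+\eps}.
\]
\end{enumerate}
The implied constants depend only on $p,\kappa,\iota,\eps$.
\end{theorem}

Both exponents are less than $1/3$ in the stated ranges, and $25/76=1/3-1/228$. In case (b) we have $L(1/2,f'\times g)=|L(1/2,f'\otimes\chi_0)|^2$, so \eqref{pos} holds. By \cite{JC} it also holds for the theta series of a ring class character. This gives the following unconditional result.

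\begin{corollary}\label{cor}
Let $q=p^n$ with $n\ge2$, and let $f$ be a cuspidal newform of weight $\kappa$, trivial nebentypus and level $p^{\cc_1}\le q^{3/19}$. For every primitive Dirichlet character $\chi$ modulo $q$,
\[
L(1/2,f\otimes\chi)\ll_{p,\kappa,\eps}q^{25/76+\eps}.
\]
If $p\equiv3\pmod4$ and $\chi$ is a ring class character of $\Q(\sqrt{-p})$ of conductor $q$, with theta series $\theta_\chi$ of level $pq^2$, then
\[
L(1/2,f\times\theta_\chi)\ll_{p,\kappa,\eps}q^{25/38+\eps}.
\]
\end{corollary}

The corresponding Weyl bounds are $q^{1/3+\eps}$ and $q^{2/3+\eps}$.

\begin{remark}
We do not remove \eqref{pos} for general $g$. We use it for levels up to $\max(M,p\sqrt N)$, which is a larger family than in \cite{Peng}. The set $\mathcal E$ consists of forms whose Hecke eigenvalues at small integers are abnormally small in mean square. It is expected to be empty for large $N$, but we cannot prove this. For its members with $\delta<2/3$ our argument still gives the Weyl bound. We make no sub-Weyl claim for $\delta\ge2/3$.
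\end{remark}

The proof is completed in Section \ref{sec5}; here is an outline. We embed $f$ in a family of size about $P=p^k$ and weight the first moment by the square of an amplifier of length $H^{1/2}$. A refined Petersson formula and Voronoi summation turn the off-diagonal terms into trilinear forms
\begin{equation}\label{tri}
\sum_{m\le H}\ \sum_{n\le XH}a_m\,b_n\,c_{n-Xm}\,\mathcal P(m/n),\qquad X=N/P^2.
\end{equation}
Here $a$ comes from the amplifier, $b$ from $g$ and $c$ from Ramanujan sums, and $\mathcal P$ is a local sum of size $P^{-1/2}$. We regard \eqref{tri} as a bilinear form in $b$ and $c$. Its matrix splits into $X$ blocks of size about $H$. If a typical block has operator norm $P^{-1/2}H^\vartheta$, then the best choice of $P$ gives
\[
L(1/2,f\times g)\ll N^{1/3+\eps}H^{(4\vartheta-3)/6}.
\]
The trivial value is $\vartheta=1$. The fourth moment of the singular values can give at best $\vartheta=3/4$, which only recovers the Weyl bound. Their sixth moment gives $\vartheta=2/3$. In that moment $b$ and $c$ no longer appear, so the long sum over $n$ can be estimated by the $p$-adic second derivative test.

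The new ingredient is this estimate, Proposition \ref{mainlocal}. The reduction of the first moment to a dual sum follows \cite{HT,Hu,Peng}, and has earlier counterparts for Eisenstein $g$ in \cite{Byk,JM}. Amplification is the method of \cite{DFI}. The use of the trace of $(\mathcal K\mathcal K^*)^3$ to bound a matrix $\mathcal K$ is familiar from the work of Guth and Maynard \cite{GM} on Dirichlet polynomials.

\section{Preliminaries}

\subsection{Notation}
Implied constants may depend on $p,\kappa,\iota,\eps$, and $\eps$ may change from line to line. We may assume that $N$ is large. We write $e(x)=e^{2\pi ix}$, $S(m,n;d)$ for the Kloosterman sum, and $\|a\|$ for the $\ell^2$-norm of a sequence.

Let $\nu$ be the valuation on $\Q_p$ and $U(j)=1+p^j\Z_p$. The measures $dx$ and $d^\times y$ give volume one to $\Z_p$ and $\Z_p^\times$. Let $\psi$ be the $p$-component of the character of $\mathbb A/\Q$ that equals $e(x)$ on $\mathbb R$. A Dirichlet character modulo $p^j$ is also viewed as a character of $\Q_p^\times$ that is trivial at $p$. Put
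\[
\nn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
\mathbf a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad
\mathbf w=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]

Let $\pi_1,\pi_2$ be the components at $p$ of $f,g$. The nebentypus $\omega$ of $g$ satisfies $\omega^2=1$, so its conductor divides $p$. We have $\lambda_g(n)\ll n^\eps$, by Deligne and Deligne--Serre in case (a), and $\lambda_g(n)=0$ for $p\mid n$. We fix an integer $k$ with
\begin{equation}\label{k}
\max(\cc_1,2)<2k<\cc_2,\qquad P=p^k.
\end{equation}

\subsection{Rankin--Selberg $L$-functions}

\begin{lemma}\label{afe}
There is a function $V_0$ with $y^jV_0^{(j)}(y)\ll_{j,A}(1+y)^{-A}$ such that, for all $f'\in\mathcal B$,
\[
L(1/2,f'\times g)=\sum_{(rn,p)=1}\frac{\omega(r)\lambda_{f'}(n)\lambda_g(n)}{r\sqrt n}\,V_0\Big(\frac{nr^2}N\Big).
\]
\end{lemma}

\begin{proof}
Let $\sigma'$ and $\sigma$ be the representations of the Weil group of $\Q_p$ attached to $f'$ and $g$. Their determinants are tame. Hence both slopes of $\sigma$ equal $\cc_2/2-1$, and the slopes of $\sigma'$ are smaller. It follows that $L(s,f'\times g)$ is entire, has conductor $N^2$ and has trivial Euler factor at $p$.

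By Deligne and Henniart \cite[Th\'eor\`eme 4.6]{DH}, if $W$ is a virtual representation of dimension $0$ and determinant $1$ whose slopes are smaller than those of $\sigma$, then $\epsilon(W\otimes\sigma)$ is a root of unity of $p$-power order. This applies to $\epsilon(\sigma'\otimes\sigma)/\epsilon(\sigma)^2$. By self-duality this ratio is $\pm1$, and as $p$ is odd it equals $1$. So the conductor, the gamma factor and the root number are independent of $f'$. The coefficients are real, and the claim follows from the approximate functional equation \cite[Theorem 5.3]{IK}.
\end{proof}

\subsection{Local $\epsilon$-factors}
For a primitive character $\chi$ modulo $p^j$, $j\ge2$, choose $\alpha_\chi\in\Z_p^\times$ with
\[
\chi(\exp y)=\psi(\alpha_\chi y/p^j)\qquad(y\in p\Z_p).
\]
As $\chi$ varies, $\alpha_\chi$ takes each unit value modulo $p^{j-1}$ equally often. For a representation $\pi$ of $\mathrm{GL}_2(\Q_p)$ put $\epsilon_\pi(\chi)=\epsilon(1/2,\pi\otimes\bar\chi,\psi)$. This is the factor at $p$ of the root number of a twist by the Dirichlet character $\chi$. We write $\epsilon_1,\epsilon_2$ for $\epsilon_{\pi_1},\epsilon_{\pi_2}$.

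\begin{lemma}\label{twist}
Let $\pi$ be generic, irreducible and unitary, with conductor $p^{\cc}$ and tame central character. There is $\Omega\in\Q_p$ with $\nu(\Omega)\ge-\cc$, and with equality if $\cc\ge4$, such that the following holds. Let $j\ge2$, $2j\ne\cc$, and let $\chi$ be primitive modulo $p^j$. Then $\pi\otimes\bar\chi$ has conductor $p^{\max(\cc,2j)}$ and trivial $L$-factor, and
\[
\epsilon_\pi(\chi\mu)=\mu\big(\alpha_\chi^2p^{-2j}+\Omega\big)\,\epsilon_\pi(\chi)
\]
for every character $\mu$ modulo $p^{\lfloor j/2\rfloor}$.
\end{lemma}

\begin{proof}
Since $p$ is odd, the Weil group representation underlying the parameter of $\pi$ is induced from a character $\xi$ of a quadratic \'etale algebra $E$. Write $\xi(\exp y)=\psi(\Tr\beta y)$ for $y\in p\mathcal O_E$. As $\xi$ is trivial on $1+p\Z_p$, we can take $\Tr\beta=0$. If $\cc\le3$ we can take $\beta=0$, and otherwise $\nu(\Nm\beta)=-\cc$. Put $\Omega=\Nm\beta$.

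The character $\theta=\xi\cdot(\bar\chi\circ\Nm)$ corresponds in the same way to $\gamma=\beta-\alpha_\chi p^{-j}$, and $\Nm\gamma=\alpha_\chi^2p^{-2j}+\Omega$ has valuation $-\max(\cc,2j)$. This gives the conductor and the $L$-factor. Up to a constant depending on $E$, $\epsilon_\pi(\chi)$ is the root number of $\theta$. By \cite[Lemme 4.16]{Del}, we have $\epsilon(\theta\theta')=\theta'(\gamma)^{-1}\epsilon(\theta)$ whenever the conductor exponent of $\theta'$ is at most half that of $\theta$. Apply this to $\theta'=\bar\mu\circ\Nm$, on each factor if $E$ is split.
\end{proof}

We write $\Omega_1,\Omega_2$ for the elements attached to $\pi_1,\pi_2$.

\subsection{Small families and the refined trace formula}
We need a version of the refined Petersson formula of \cite{Hu,HPY} in which the weights are monotone in the family, and we include a proof. For $q=p^j$ with $j\ge k$ and $x\in\Z_p^\times$, put
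\[
S_1(x;q)=\frac q{\varphi(q)}\sideset{}{^*}\sum_{\chi\bmod q}\overline{\epsilon_1(\chi)}\,\chi(x),
\]
where the star restricts the sum to primitive characters. If $\pi_1$ is unramified, this is $S(x,1;q)$.

\begin{proposition}\label{petersson}
For each $l\ge k$ there are weights $w_l(f')\ge0$, supported on the newforms of weight $\kappa$, trivial nebentypus and level dividing $p^{\max(\cc_1,l)}$, such that
\begin{equation}\label{weights}
w_k(f)\gg M^{-\eps}P^{-1},\qquad w_l(f')\le(p+1)\,w_{l+1}(f'),
\end{equation}
and, for $(mn,p)=1$,
\[
\sum_{f'}w_l(f')\lambda_{f'}(m)\lambda_{f'}(n)=\delta_{m=n}+2\pi(-1)^{\kappa/2}\sum_{j\ge l}\Delta_j(m,n).
\]
Here, with $q=p^j$,
\[
\Delta_j(m,n)=\sum_{(d,p)=1}\frac{S(\bar q^2m,n;d)\,S_1(mn/d^2;q)}{qd}\,J_{\kappa-1}\Big(\frac{4\pi\sqrt{mn}}{qd}\Big).
\]
\end{proposition}

\begin{proof}
Let $K_l\subset\mathrm{PGL}_2(\Q_p)$ be the image of the group of matrices with unit determinant and entries in
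\[
\begin{pmatrix}\Z_p&p^{-k}\Z_p\\ p^l\Z_p&\Z_p\end{pmatrix}.
\]
Then $K_k$ is conjugate to $\mathrm{PGL}_2(\Z_p)$, and we give it volume one. Also $[K_l:K_{l+1}]\le p+1$. We realize $\pi_1$ and the component $\pi'$ of $f'$ in their Kirillov models. Let $v\in\pi_1$ and $v'\in\pi'$ be the characteristic function of $\Z_p^\times$. The vector $v$ is fixed by $K_0(p^{\max(\cc_1,2)})$. Put
\[
\Phi(\gamma)=\langle\pi_1(\gamma)v,v\rangle,\qquad\phi_l=\mathbf 1_{K_l}\overline\Phi.
\]

Use $\phi_l$ as the test function at $p$ in the adelic Petersson formula \cite{KL,HPY}, with the standard choices at the other places. Since $\phi_l$ is bi-invariant under $\mathbf a(\Z_p^\times)$, the spectral side is
\[
C\sum_{f'}\frac{\langle\pi'(\phi_l)v',v'\rangle}{L^{(p)}(1,\sym^2f')}\lambda_{f'}(m)\lambda_{f'}(n),\qquad C=C(p,\kappa)>0,
\]
and the geometric side is
\[
\delta_{m=n}\int\phi_l(\nn(x))\psi(mx)\,dx+2\pi(-1)^{\kappa/2}\sum_{c\ge1}\frac{S(\bar q^2m,n;d)\,I_c}{c}J_{\kappa-1}\Big(\frac{4\pi\sqrt{mn}}c\Big).
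\]
Here $c=qd$ with $q=p^j$ and $p\nmid d$, and
\[
I_c=\iint\phi_l(\nn(x)\gamma_c\nn(y))\psi(mx+ny)\,dx\,dy,\qquad\gamma_c=\mathbf a(c^{-2})\mathbf w.
\]
We define $w_l(f')$ to be $1-1/p$ times the coefficient of $\lambda_{f'}(m)\lambda_{f'}(n)$ on the spectral side.

\emph{The weights.} The statement about levels follows from the bi-invariance of $\phi_l$ under $K_0(p^{\max(\cc_1,l)})$. We have
\[
\langle\pi'(\phi_l)v',v'\rangle=\operatorname{vol}(K_l)\,\|\mathrm{pr}_l(\bar v\otimes v')\|^2,
\]
where $\mathrm{pr}_l$ is the projection of $\bar\pi_1\otimes\pi'$ onto its $K_l$-invariants. This proves nonnegativity and the second part of \eqref{weights}. Let $\mathcal V\subset\pi_1$ be the space fixed by the principal congruence subgroup of $K_k$ of level $p^k$. It contains $v$ and has dimension $O(P)$ by \cite{Cas}. Pairing $\bar v\otimes v$ with the identity tensor in $\bar{\mathcal V}\otimes\mathcal V$ gives $\|\mathrm{pr}_k(\bar v\otimes v)\|^2\ge1/\dim\mathcal V$. Since $L^{(p)}(1,\sym^2f)\ll M^\eps$, the first part of \eqref{weights} follows.

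\emph{The orbital integrals.} The diagonal integral is $(1-1/p)^{-1}$. In $\mathrm{PGL}_2$ we have
\[
\gamma:=\nn(x)\gamma_c\nn(y)=\begin{pmatrix}cx&b\\c&cy\end{pmatrix},\qquad b=cxy-c^{-1}.
\]
So $\gamma\in K_l$ if and only if $j\ge l$, $x,y\in q^{-1}\Z_p$ and $\nu(b)\ge-k$. Let $j\ge l$. By the local functional equation, for $\chi$ modulo $q$ the restriction of $\pi_1(\gamma_c)(\chi v)$ to $\Z_p^\times$ is
\begin{equation}\label{lfe}
z\mapsto\epsilon_1(\chi)\bar\chi(z/d^2)\ \text{ if $\chi$ is primitive},\qquad 0\ \text{ otherwise}.
\end{equation}

We claim that $\Phi(\gamma)=0$ if $x,y\in q^{-1}\Z_p$ and $\nu(b)<-k$. If $cy$ is not a unit, then $\pi_1(\nn(y))v$ is a combination of vectors $\chi v$ with $\chi$ imprimitive, and \eqref{lfe} gives the claim. If $t=cy$ is a unit, then
\[
\Phi(\gamma)=\int_{\Z_p^\times}\psi(bz/t)\,W(z/t^2)\,d^\times z,\qquad W=\pi_1\begin{pmatrix}1&0\\c/t&1\end{pmatrix}v.
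\]
The function $W$ is $U(k)$-invariant because $j+k\ge\max(\cc_1,2)$. So the integral vanishes.

We may therefore drop the condition on $b$. Integrating over $x,y\in q^{-1}\Z_p$ and using \eqref{lfe}, we get
\[
I_c=q^2\,\overline{\big\langle\pi_1(\gamma_c)\mathbf 1_{n+q\Z_p},\mathbf 1_{m+q\Z_p}\big\rangle}=(1-1/p)^{-1}S_1(mn/d^2;q).\qedhere
\]
\end{proof}

\section{Bounds for local sums}

In this section $j\ge k$, $2j\ne\cc_2$, $q=p^j$ and $h=\lfloor j/2\rfloor$. We study
\[
\mathcal P_j(x)=\frac1{\varphi(q)}\sideset{}{^*}\sum_{\chi\bmod q}\overline{\epsilon_1(\chi)}\,\epsilon_2(\chi)\,\chi(x),\qquad x\in\Z_p^\times,
\]
which plays the role of the integral of two Whittaker functions in \cite{Peng}. Put
\[
Q=\max(N,q^2),\qquad X=Q/q^2,\qquad Y=q^2\Omega_1,\qquad u=N\Omega_2.
\]
Then $u$ is a unit and $Y\in(q^2/M)\Z_p\subset p\Z_p$.

\subsection{$p$-adic stationary phase}

\begin{lemma}\label{phase}
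(1) If $q^2>N$, then $\mathcal P_j(x)\ll q^{3/2}/N$.

(2) Let $q^2<N$, and let $x$ range over one unit class modulo $p$. If $ux$ is not a square modulo $p$, then $\mathcal P_j(x)=0$. Otherwise $\mathcal P_j=\sum_s\mathcal P_{j,s}$, where $s$ runs over the two analytic branches of
\[
s(x)=\Big(\frac{ux-Y}{1-Xx}\Big)^{1/2},
\]
each $\mathcal P_{j,s}$ is $O(q^{-1/2})$, and
\begin{equation}\label{additive}
\mathcal P_{j,s}(x(1+y))=\psi(s(x)y/q)\,\mathcal P_{j,s}(x)\qquad(y\in p^{j-h}\Z_p).
\end{equation}
\end{lemma}

\begin{proof}
Replace $\chi$ by $\chi\mu$ and average over $\mu$ modulo $p^h$. By Lemma \ref{twist}, this restricts the sum to those $\chi$ for which
\begin{equation}\label{stat}
x\,\frac{\alpha_\chi^2+uq^2/N}{\alpha_\chi^2+Y}\in p^{\Z}U(h).
\end{equation}

If $q^2>N$, this says that $(uq^2/N-Y)/(\alpha_\chi^2+Y)\equiv x^{-1}-1\pmod{p^h}$. The numerator has valuation $2j-\cc_2$. If $h>2j-\cc_2$, then $\alpha_\chi^2$ is determined modulo $p^{h-2j+\cc_2}$, which gives (1). Otherwise (1) is trivial.

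If $q^2<N$, then $p\mid X$, and \eqref{stat} says that $\alpha_\chi^2(1-Xx)\equiv ux-Y\pmod{p^h}$. Let $\mathcal P_{j,s}(x)$ be the part of the sum with $\alpha_\chi\equiv s(x)\pmod{p^h}$. It has $O(q/p^h)$ terms. Replacing $x$ by $x(1+y)$ does not change the set of these $\chi$, and multiplies each term by $\chi(1+y)=\psi(s(x)y/q)$.
\end{proof}

\subsection{Main local result}
We use the $p$-adic form of the decoupling theorem for the parabola of Bourgain and Demeter \cite{BD}. The following statement is a special case of a result of Wooley \cite[Corollary 3.2]{Woo}; see also \cite{GLY}.

\begin{lemma}\label{dec}
Let $z_m\in\Z_p$ be pairwise incongruent modulo $p^r$, and let $a_m\ge0$. Then $\sum a_{m_1}\cdots a_{m_6}\ll p^{\eps r}\|a\|^6$, where the sum is over the solutions of
\[
\sum_{i=1}^6(-1)^iz_{m_i}\equiv\sum_{i=1}^6(-1)^iz_{m_i}^2\equiv0\pmod{p^{2r}}.
\]
\end{lemma}

By Cauchy's inequality, the same bound holds when the two sums are given any prescribed values modulo $p^{2r}$.

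\begin{proposition}\label{mainlocal}
Let $q^2<N$ and $1\le H\le N$. Let $a_m$ be supported on $[1,H]$ and $b_n$ on an interval $I$ of length $XH$, both vanishing on multiples of $p$. Let $|c_t|\le1$. Then
\[
\sum_{m,n}a_mb_nc_{n-Xm}\mathcal P_j(m/n)\ll N^\eps\|a\|\,\|b\|\Big(\frac{XH}q\Big)^{1/2}R(q,H)^{1/6},
\]
where
\begin{equation}\label{R}
R(q,H)=H+\frac{H^2q^{5/2}}N+H^3\Big(\frac1{q^{1/2}}+\frac{q^2}N+\frac M{q^2}\Big).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to a trace.} We may restrict $m$ and $n$ to fixed unit classes $m_0$ and $n_0$ modulo $p$, and replace $\mathcal P_j$ by one of the functions $\mathcal P_{j,s}$. Put $G=q^{1/2}\mathcal P_{j,s}$, so that $G\ll1$. Define a matrix $\mathcal K$, with rows indexed by the $n\in I$ in our class, by
\[
\mathcal K(n,n-Xm)=a_mG(m/n),
\]
all other entries being zero. It is the direct sum of blocks $\mathcal K_r$, one for each class $r$ modulo $X$. Each block has $O(H)$ nonzero columns. With $b^{(r)}$ the restriction of $b$ to the class $r$, H\"older's inequality gives
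\begin{equation}\label{holder}
\sum_{n,t}b_n\mathcal K(n,t)c_t\ll H^{1/2}\sum_r\|b^{(r)}\|\,\|\mathcal K_r\|_{\mathrm{op}}\le H^{1/2}X^{1/3}\|b\|\big(\tr(\mathcal K\mathcal K^*)^3\big)^{1/6}.
\end{equation}
So it suffices to prove that
\begin{equation}\label{trace}
\tr(\mathcal K\mathcal K^*)^3\ll N^\eps X\,R(q,H)\,\|a\|^6.
\end{equation}

Expanding the trace gives
\begin{equation}\label{expand}
\tr(\mathcal K\mathcal K^*)^3\le\sum_{m_1+m_3+m_5=m_2+m_4+m_6}|a_{m_1}\cdots a_{m_6}|\,\Big|\sum_n\Pi(n)\Big|.
\end{equation}
Here
\[
\Pi(n)=\prod_{i\text{ odd}}G(m_i/n_i)\prod_{i\text{ even}}\overline{G(m_i/n_i)},
\]
with $n_1=n_6=n$, $n_2=n_3=n+X(m_2-m_1)$ and $n_4=n_5=n_3+X(m_4-m_3)$. The variable $n$ runs over the class $n_0$ in a subinterval of $I$ that depends on the $m_i$.

\emph{Step 2: the phase.} By \eqref{additive}, for every integer $t$ we have
\begin{equation}\label{linear}
\Pi(n+p^{j-h}t)=\psi\big(tD(n)/p^h\big)\Pi(n),\qquad D(n)=\sum_{i=1}^6(-1)^i\frac{s(m_i/n_i)}{n_i}.
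\end{equation}
Let $z_m\in U(1)$ be the square root of $m/m_0$. Since $p$ is odd, the expression
\[
\frac{s(m_i/n_i)}{n_i}=\frac1{n_i}\Big(\frac{um_i-Yn_i}{n_i-Xm_i}\Big)^{1/2}
\]
is a power series in $n-n_0$, $X$ and $Y$ with coefficients in $\Z_p$. At $X=Y=0$ it equals $C_0z_{m_i}(n/n_0)^{-3/2}$, where the unit $C_0$ does not depend on $i$. Define $\lambda$ by $p^\lambda=\min(p^h,X,q^2/M)$. Then
\begin{equation}\label{D}
D(n)=C_0\,\Theta\cdot(n/n_0)^{-3/2}+p^\lambda E(n),\qquad\Theta=\sum_{i=1}^6(-1)^iz_{m_i},
\end{equation}
where $E(n)\in\Z_p$ and $\nu(E(n)-E(n'))\ge\nu(n-n')$.

\emph{Step 3: nondegenerate tuples.} Suppose that $v:=\nu(\Theta)\le\lambda-2$. By \eqref{D},
\[
\nu(D(n))=v,\qquad\nu\big(D(n)-D(n')\big)=v+\nu(3)+\nu(n-n').
\]
So, as $n$ runs through its class modulo $p^{j-h}$, the value $D(n)$ modulo $p^h$ is a nonzero multiple of $p^v$, and each value occurs $O(p^v)$ times. Summing the geometric progressions in \eqref{linear}, we obtain
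\[
\sum_n\Pi(n)\ll p^v\sum_{0<t<p^{h-v}}\frac{p^{h-v}}t\ll q^{1/2}\log q.
\]
The total weight of all tuples in \eqref{expand} is $\big\||a|*|a|*|a|\big\|^2\le H^2\|a\|^6$. So these tuples contribute $O(N^\eps H^2q^{1/2}\|a\|^6)$.

\emph{Step 4: degenerate tuples.} The remaining tuples satisfy
\[
\sum(-1)^iz_{m_i}\equiv0\pmod{p^{\lambda-1}},\qquad\sum(-1)^iz_{m_i}^2=0.
\]
Choose $r$ with $H\le p^r<pH$. The $z_m$ are pairwise incongruent modulo $p^r$, and $\Theta$ has $O(1+H^2p^{-\lambda})$ possible values modulo $p^{2r}$. By Lemma \ref{dec} and the trivial bound $\sum_n\Pi(n)\ll XH$, these tuples contribute
\[
\ll N^\eps XH(1+H^2p^{-\lambda})\|a\|^6.
\]
Since $X=N/q^2$, the two contributions give \eqref{trace}.
\end{proof}

\section{Voronoi summation formula}

We keep the notation of the previous section. In case (a) put $\mathcal J_+=J_{\iota-1}$ and $\mathcal J_-=0$. In case (b) put $\mathcal J_+=-Y_0$ and $\mathcal J_-=\frac2\pi\chi_0(-1)K_0$, where $Y_0$ and $K_0$ are the usual Bessel functions.

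\begin{lemma}\label{vor}
Let $\chi$ be primitive modulo $q$, let $(ap,d)=1$, and let $W\in C_c^\infty(0,\infty)$. Then
\begin{multline*}
\sum_{(n,p)=1}\lambda_g(n)\chi(n)e\Big(\frac{an}d\Big)W(n)=C_g\frac{\epsilon_2(\chi)\,\omega(d)\chi^2(d)}{d\sqrt Q}\\
\times\sum_{\substack{n\in\Z\\(n,p)=1}}\lambda_g(|n|)\bar\chi(n)e\Big(-\frac{\overline{aQ}n}d\Big)\int_0^\infty W(x)\mathcal J_{\operatorname{sgn}n}\Big(\frac{4\pi\sqrt{|n|x}}{d\sqrt Q}\Big)dx,
\end{multline*}
where $C_g$ depends only on $g$ and $|C_g|=2\pi$.
\end{lemma}

\begin{proof}
By Lemma \ref{twist}, $g\otimes\chi$ is a newform of level $Q$ and nebentypus $\omega\chi^2$. The statement is its Voronoi formula for a modulus coprime to the level \cite[Theorem A.4]{KMV}, with the Atkin--Lehner pseudo-eigenvalue written as a root number. The same formula holds in case (b). Indeed, both $\chi\chi_0$ and $\chi\bar\chi_0$ are ramified at $p$, so the constant terms at $\infty$ and at $a/d$ vanish.
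\end{proof}

Let $V$ be smooth and supported on $[1/2,2]$, with $V^{(i)}\ll_i1$. For $\beta_1,\beta_2>0$ put
\[
I_\pm(\beta_1,\beta_2)=\beta_2\int_0^\infty\frac{V(x)}{\sqrt x}J_{\kappa-1}(4\pi\beta_1\sqrt x)\,\mathcal J_\pm(4\pi\beta_2\sqrt x)\,dx.
\]

\begin{lemma}\label{mellin}
Fix $0\le\sigma<\rho<3$. There are functions $\mathcal I_\pm$ with $L^1$-norm $O_{\rho,\sigma}(1)$ such that
\[
I_\pm(\beta_1,\beta_2)=\iint\mathcal I_\pm(\tau_1,\tau_2)\,\beta_1^{\rho+i\tau_1}\beta_2^{-\sigma+i\tau_2}\,d\tau_1\,d\tau_2.
\]
\end{lemma}

\begin{proof}
Since $0<\rho<\kappa-1$, we have $J_{\kappa-1}(4\pi y)=\int_{(-\rho)}\tilde J(s)y^{-s}ds$ with $\tilde J(s)\ll(1+|s|)^{-\rho-1}$. Write $V(y^2)=\int\tilde V(z)y^{-z}dz$, where $\tilde V$ is entire and decays rapidly on vertical lines. The integral $\mathcal G_\pm(z)=\int_0^\infty\mathcal J_\pm(4\pi y)y^{-z}dy$ converges for $1/2<\Re z<1$. Its evaluation in gamma functions shows that it is holomorphic for $\Re z<1$, and is $O((1+|z|)^{-\Re z})$ on vertical lines there. Therefore
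\[
I_\pm(\beta_1,\beta_2)=2\int_{(-\rho)}\int_{(-\sigma)}\tilde J(s)\tilde V(z-s)\mathcal G_\pm(z)\,\beta_1^{-s}\beta_2^{z}\,dz\,ds.
\]
The double integral converges absolutely because $\sigma<\rho$.
\end{proof}

For $Z\ge1$ and $(m,p)=1$ define
\[
A_{j,Z}(m)=\sum_{(n,p)=1}\frac{\lambda_g(n)}{\sqrt n}V\Big(\frac nZ\Big)\Delta_j(m,n).
\]
Open both Kloosterman sums in $\Delta_j$ and apply Lemma \ref{vor}. The factors $\chi(d^{-2})$ and $\chi^2(d)$ cancel, so the sum over $\chi$ becomes $\mathcal P_j(m/n)$. The sum over $a$ modulo $d$ becomes the Ramanujan sum $S(\bar q^2m-\bar Qn,0;d)=S(n-Xm,0;d)$. We arrive at
\begin{multline}\label{dual}
A_{j,Z}(m)=C_g\sum_{\substack{n\in\Z\\(n,p)=1}}\frac{\lambda_g(|n|)}{\sqrt{|n|}}\,\mathcal P_j\Big(\frac mn\Big)\\
\times\sum_{(d,p)=1}\frac{\omega(d)S(n-Xm,0;d)}d\,I_{\operatorname{sgn}n}\Big(\frac{\sqrt{mZ}}{qd},\frac{\sqrt{|n|Z}}{d\sqrt Q}\Big).
\end{multline}
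The ratio of the two arguments of $I_\pm$ is $(Xm/|n|)^{1/2}$, which does not involve $d$.

\section{Completion of the proof}\label{sec5}

\subsection{The amplified first moment}

\begin{proposition}\label{offdiag}
Let $y_m$ be supported on integers $m\le H\le N$ coprime to $p$. Then
\[
\sum_my_mA_{j,Z}(m)\ll(NZq)^\eps\|y\|\times\begin{cases}(NH/q^3)^{1/2}R(q,H)^{1/6},&q^2<N,\\ (Z/N)H^2q^{-1/2},&q^2>N.\end{cases}
\]
\end{proposition}

\begin{proof}
\textbf{Case 1: $q^2>N$.} Here $X=1$. Lemma \ref{mellin} with $\sigma=1+\eps$ and $\rho=3-\eps$ bounds the last factor of \eqref{dual} by
\[
\Big(\frac{mZ}{q^2d^2}\Big)^{1-\eps}\Big(\frac m{|n|}\Big)^{(1+\eps)/2}.
\]
We bound the Ramanujan sum by $d$ and use Lemma \ref{phase}(1). The sums over $d$ and $n$ converge, and
\[
A_{j,Z}(m)\ll(Nq)^\eps\,\frac{q^{3/2}}N\cdot\frac{H^{3/2}Z}{q^2}.
\]
Finally $\sum|y_m|\le H^{1/2}\|y\|$.

\textbf{Case 2: $q^2<N$.} Here $p\mid X$, so $n-Xm\ne0$. We treat the two signs of $n$ separately. Cut the range $|n|\le XH$ into dyadic intervals, and on these take $\sigma=0$. Cut the rest into the intervals $\ell XH<|n|\le(\ell+1)XH$ with $\ell\ge1$, and on these take $\sigma=2$. In both cases apply Lemma \ref{mellin} with $\rho=\sigma+\eps$.

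For fixed $\tau_1,\tau_2$, each interval contributes $O(Z^\eps)$ times a sum of the form treated in Proposition \ref{mainlocal}, with
\[
|a_m|\le H^\eps|y_m|,\qquad|b_n|\le\frac{|\lambda_g(|n|)|}{\sqrt{|n|}}\Big(\frac{XH}{|n|}\Big)^{\sigma/2},
\]
and
\[
c_t=\sum_{(d,p)=1}\frac{\omega(d)S(t,0;d)}{d^{1+\eps+i\tau_1+i\tau_2}}\ll\sum_d\frac{(t,d)}{d^{1+\eps}}\ll|t|^\eps.
\]
We have $\|b\|\ll N^\eps$ on each of the $O(\log N)$ dyadic intervals, and $\|b\|\ll N^\eps\ell^{-3/2+\eps}$ on the $\ell$-th of the others. Apply Proposition \ref{mainlocal} and sum over the intervals.
\end{proof}

Let $x_r$ be complex numbers supported on integers $r\le B$ coprime to $p$. For $k\le l<\cc_2$ put
\[
\mathcal M_l=\sum_{f'}w_l(f')\Big|\sum_rx_r\lambda_{f'}(r)\Big|^2L(1/2,f'\times g).
\]
All the forms in this sum lie in $\mathcal B$.

\begin{theorem}\label{moment}
Assume \eqref{pos} and \eqref{k}, and let $1\le B\le N^{1/16}$. Then
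\[
\mathcal M_k\ll N^\eps\|x\|^2\Big(1+\frac{N^{1/2}B}{P^{3/2}}R(P,B^2)^{1/6}\Big).
\]
\end{theorem}

\begin{proof}
Put $H=B^2$. By the Hecke relations, the square in $\mathcal M_l$ equals $\sum_{m\le H}y_m\lambda_{f'}(m)$, where
\[
y_m=\sum_d\sum_{rr'=m}x_{dr}\bar x_{dr'}.
\]
The divisor bound gives $\|y\|\ll N^\eps\sum_d\sum_r|x_{dr}|^2\ll N^\eps\|x\|^2$.

By Lemma \ref{afe} and Proposition \ref{petersson},
\[
\mathcal M_l=\mathcal D+\sum_{j\ge l}\mathcal O_j,
\]
where $\mathcal D$ comes from the diagonal, $\mathcal O_j$ comes from $\Delta_j$, and neither depends on $l$. We have $\mathcal D\ll N^\eps\sum|y_m|m^{-1/2}\ll N^\eps\|y\|$. In $\mathcal O_j$ we apply a smooth dyadic partition to $n$ and use Proposition \ref{offdiag}. By the decay of $V_0$, the sums over $r$ in Lemma \ref{afe} and over $Z$ cost a factor $N^\eps$. Hence
\[
\sum_{2j>\cc_2}|\mathcal O_j|\ll N^\eps\|y\|H^2N^{-1/4}\ll N^\eps\|y\|.
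\]
Since $q^{-3/2}R(q,H)^{1/6}$ decreases with $q$, we also get
\[
\sum_{2k\le2j<\cc_2}|\mathcal O_j|\ll N^\eps\|y\|\Big(\frac{NH}{P^3}\Big)^{1/2}R(P,H)^{1/6}.
\]
This finishes the proof if $\cc_2$ is odd.

If $\cc_2=2t$, there remains $\mathcal O_t=\mathcal M_t-\mathcal M_{t+1}$. By \eqref{pos} and \eqref{weights} we have $0\le\mathcal M_t\le(p+1)\mathcal M_{t+1}$. Therefore
\[
\mathcal O_t\ll\mathcal M_{t+1}=\mathcal D+\sum_{j>t}\mathcal O_j\ll N^\eps\|y\|.\qedhere
\]
\end{proof}

Now take $x_r=\lambda_f(r)$, and put
\[
S_f(B)=\sum_{r\le B,\ p\nmid r}\lambda_f(r)^2.
\]
By \eqref{pos} we may drop all terms except $f'=f$. With \eqref{weights} this gives
\begin{equation}\label{final}
L(1/2,f\times g)\ll\frac{N^\eps P}{S_f(B)}\Big(1+\frac{N^{1/2}B}{P^{3/2}}R(P,B^2)^{1/6}\Big).
\end{equation}

\subsection{The size of the amplifier}

\begin{lemma}\label{amp}
Let $N^\eps\le B\le N$.
\begin{enumerate}
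\item If $B\ge M^{1/2}N^\eps$, then $S_f(B)\gg BN^{-\eps}$.
\item We have $S_f(B)\gg B/\log B$ for all but $O(N^\eps)$ forms $f\in\mathcal B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The generating series of $S_f$ is $\zeta^{(p)}(s)L^{(p)}(s,\sym^2f)/\zeta^{(p)}(2s)$. In the notation of the proof of Lemma \ref{twist}, the adjoint of $\operatorname{Ind}\xi$ is the sum of a tame character and $\operatorname{Ind}(\xi/\xi')$, where $\xi'$ is the Galois conjugate of $\xi$. So $\sym^2f$ has conductor $O(M)$. Insert a smooth minorant and move the contour to $\Re s=1/2+\eps'$. The convexity bound and the lower bound for $L(1,\sym^2f)$ in \cite{HL} give, for every $\eps'>0$,
\[
S_f(B)\ge c(\eps')BM^{-\eps'}-O_{\eps'}\big(B^{1/2+\eps'}M^{1/4+\eps'}\big)
\]
with $c(\eps')>0$. Take $\eps'$ small in terms of $\eps$.

(2) If $f$ does not have complex multiplication, let $\Pi_f=\sym^2f$, which is cuspidal on $\mathrm{GL}_3$. Otherwise $\sym^2f=\chi_{-p}\boxplus\Pi_f$ with $\Pi_f$ cuspidal on $\mathrm{GL}_2$. The map $f\mapsto\Pi_f$ is at most two-to-one, by Ramakrishnan's appendix to \cite{DK}. The large sieve of Duke and Kowalski \cite[Theorem 4]{DK} applies to any family of $N^{O(1)}$ distinct cuspidal representations of conductor $N^{O(1)}$ that satisfy the Ramanujan conjecture and have a common component at infinity. It gives a constant $A$ such that, for $T\ge N^A$,
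\begin{equation}\label{sieve}
\sum_{f\in\mathcal B}\Big|\sum_{n\le T}a_n\lambda_{\Pi_f}(n)\Big|^2\ll T^{1+\eps}\|a\|^2.
\end{equation}

Let $\Lambda$ be the set of primes $\ell\le B$ other than $p$, and suppose that $S_f(B)\le|\Lambda|/2$. Since $\lambda_f(\ell)^2=1+\lambda_{\sym^2f}(\ell)$, we have $|\sum_{\ell\in\Lambda}\lambda_{\Pi_f}(\ell)|\gg|\Lambda|$. Raise this to the power $J$, where $J\ll_\eps1$ is the least integer with $B^J\ge N^A$. The terms with a repeated prime contribute $O(|\Lambda|^{J-1})$. So $|\sum_n\lambda_{\Pi_f}(n)|\gg|\Lambda|^J$, where $n$ runs over the products of $J$ distinct primes in $\Lambda$. Apply \eqref{sieve} with $T=B^J\le N^{A+1}$. The number of such $f$ is $\ll T^{1+\eps}|\Lambda|^{-J}\ll N^{O(\eps)}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By \eqref{R},
\begin{equation}\label{RB}
R(P,B^2)=B^2+\frac{B^4P^{5/2}}N+\frac{B^6}{P^{1/2}}+\frac{B^6P^2}N+\frac{B^6M}{P^2}.
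\end{equation}
In each case below, $P$ is the least power of $p$ that is at least the stated quantity. Condition \eqref{k} then holds for large $N$.

(1) Take $B=N^\beta$ with $\beta=\max(3/76,\delta/2)+\eps\le1/20$, and $P\asymp N^{4/13}B^{20/13}$. Since $M\le B^2$, the five terms of \eqref{RB} are $O(N^{e/13})$ with, respectively,
\[
e=26\beta,\quad102\beta-3,\quad68\beta-2,\quad118\beta-5,\quad64\beta-8.
\]
For $3/76\le\beta\le1/20$ the second is the largest, and the bracket in \eqref{final} is $O(1)$. By Lemma \ref{amp}(1),
\[
L(1/2,f\times g)\ll N^\eps P/B\ll N^{(4+7\beta)/13+\eps}.
\]
This is the stated bound.

(2) Take $B=N^\beta$ with $\beta=\min(3/76,(6-9\delta)/20)$, and $P\asymp N^{1/3}B^{8/9}$. The last four terms of \eqref{RB} are $O(B^2)$ provided that, respectively,
\[
\beta\le\frac3{76},\qquad\beta\le\frac3{64},\qquad\beta\le\frac3{52},\qquad\beta\le\frac{6-9\delta}{20}.
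\]
All four conditions hold. So the bracket in \eqref{final} is again $O(1)$, and
\[
L(1/2,f\times g)\ll\frac{N^{1/3+8\beta/9+\eps}}{S_f(N^\beta)}.
\]
Let $\mathcal E$ be the set of $f\in\mathcal B$ with $\delta<2/3$ and $S_f(N^\beta)<N^{\beta-\eps}$. It does not depend on $g$. Its members have $\beta>\eps$, because $S_f\ge1$. There are $O(\log N)$ possible levels, so Lemma \ref{amp}(2) gives $|\mathcal E|\ll N^\eps$. For $f\notin\mathcal E$ we obtain the exponent
\[
\frac13-\frac\beta9=\max\Big\{\frac{25}{76},\frac{6+\delta}{20}\Big\}.
\]
This proves Theorem \ref{main}.

The choice $B=1$, $P\asymp N^{1/3}$ in \eqref{final} gives the Weyl bound for every $f$ with $\delta<2/3$. Finally, Corollary \ref{cor} is Theorem \ref{main}(1) with $\delta\le3/38$, applied to $g$ of type (b) with $N=q^2$, and to $g=\theta_\chi$ with $N=pq^2$. \qed

\end{document}
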